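\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\md}{mod}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\PP}{\mathbf P}
\newcommand{\Dsg}{D_{\mathrm{sg}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\newenvironment{recalled}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1}.}\ \itshape}{\par\medskip}

\title{Gorenstein Linkage and Chow groups of ramified regular local rings}
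\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the glicci conjecture in ramified regular local rings of mixed characteristic $(0,p)$. For excellent rings we prove it when $\dim R\le p+4$, and for all ideals of dimension at most three with no restriction on $p$ or $\dim R$. For odd $p$ we show that the conjecture for $R$ is equivalent to the Claborn--Fossum conjecture for $R$, that is, to the vanishing of its Chow groups. We also show that a weak form of resolution of singularities implies the conjecture in every regular local ring. The residue field is arbitrary. The proofs realize cones in a singularity category by Gorenstein links, and move cycles by complete intersection links.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The modern theory of linkage goes back to Peskine and Szpiro \cite{PS}, and its Gorenstein version to Schenzel \cite{Sch}. Two proper ideals $I,J$ of a Gorenstein local ring are \emph{Gorenstein linked} if $K:I=J$ and $K:J=I$ for some Gorenstein ideal $K$. An ideal is \emph{glicci} if finitely many such links lead from it to a complete intersection. It is \emph{licci} if every $K$ can be taken to be a complete intersection. Glicci ideals are Cohen--Macaulay, and the main problem of the subject, raised for projective space in \cite{KMMNP}, is the converse. Its local form is the following; see \cite[Conjecture~1.1]{Som}.

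\begin{conjecture}[glicci conjecture]\label{conj}
Every Cohen--Macaulay ideal of positive height in a regular local ring is glicci.
\end{conjecture}

This is classical in heights one and two. Building on Casanellas, Drozd and Hartshorne \cite{CDH}, Somasundaram proved it for $\m$-primary ideals when the residue field is infinite, and for ideals of dimensions one and two in power series rings over an infinite field \cite[Theorems~7.9 and~9.1]{Som}. The second result depends on linear projections.

This paper concerns the rings in which no such projections exist. A regular local ring $(R,\m)$ of mixed characteristic $(0,p)$ is \emph{ramified} if $p\in\m^2$. Such a ring need not be smooth over any discrete valuation ring, and Gersten's conjecture can fail for it \cite{Fel,OAI}. Our main result, proved in Section~7, places no restriction on the ramification or on the residue field.

\begin{recalled}{main}
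Let $R$ be a regular local ring of residue characteristic $p>0$, and let $I$ be a Cohen--Macaulay ideal of positive height. Then $I$ is glicci in each of the following cases:
\begin{enumerate}
\item[(a)] $R$ is excellent and $\dim R\le p+4$;
\item[(b)] $R$ is excellent and $\dim R/I\le 3$;
\item[(c)] $\dim R\le p+1$;
\item[(d)] $R=B[[t_1,\ldots,t_s]]$, where $B$ is a complete regular local ring with $\dim B\le p+1$.
\end{enumerate}
\end{recalled}

Thus in each dimension the conjecture holds for all but finitely many residue characteristics. We do not prove it for all ramified rings. The cases that remain turn out to be another well known problem. Claborn and Fossum \cite{CF} asked whether the Chow groups $\CH^j(R)$ of a regular local ring vanish for $j>0$.

\begin{recalled}{equivalence}
Let $R$ be a regular local ring. If $\CH^j(R)=0$ for all $j>0$, then Conjecture~\ref{conj} holds for $R$. The converse is true if the residue characteristic is not two.
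\end{recalled}

The vanishing is known for rings that contain a field \cite{Qui,Pan} and for unramified rings \cite{GL,Ska}, so the theorem leaves only ramified rings in question. For these, the Chow groups are known to be torsion \cite{GS}; see \cite{Dut} for a survey. We also obtain a conditional result with no bound on the dimension.

\begin{recalled}{conditional}
Fix a prime $p$. Assume that every integral affine scheme of finite type over $\mathbb Z_{(p)}$ has a projective alteration of degree prime to $p$ whose local rings are complete intersections. Then Conjecture~\ref{conj} holds for every regular local ring of residue characteristic $p$.
\end{recalled}

The recent preprint \cite[Theorem~1.2]{Cob} also treats the Chow groups of regular local rings, in connection with algebraic cobordism and resolution of singularities. Nothing here depends on it, and we claim no priority for deducing their vanishing from resolution. By Theorem~\ref{equivalence}, any unconditional vanishing theorem gives Conjecture~\ref{conj} in full.

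Section~2 lists the results that we quote. In Section~3 we show that certain cones in the singularity category are realized by Gorenstein links. This recasts \cite[Proposition~3.4]{CDH} and \cite[Proposition~6.2]{Som}. In Section~4 we combine a construction from \cite[Section~10]{Som} with a theorem of Thomason to show that glicciness is detected in a Grothendieck group. Section~5 compares that group with the Chow groups.

In Section~6 we show that a locally licci subscheme of $\mathbb P^m_R$ of codimension greater than $m$ can be linked away from the closed fiber, and hence to the empty scheme. Applied to alterations and resolutions, this gives the vanishing needed in Section~7. The use of residual schemes to improve cycles goes back to Hironaka \cite{Hir}, and the deformation of chains of links to Huneke and Ulrich \cite{HU}. Section~8 records two questions.

\subsection{Notation and conventions}
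\begin{itemize}
\item[$(i)$] Rings are Noetherian and modules are finitely generated. A proper ideal is Cohen--Macaulay or Gorenstein if its quotient ring is. MCM means maximal Cohen--Macaulay.
\item[$(ii)$] $(R,\m)$ is a regular local ring. The group $\CH^j(R)$ is the free abelian group on the primes of height $j$, modulo the cycles of the modules $R/(P,f)$, where $P$ is a prime of height $j-1$ and $f\notin P$.
\item[$(iii)$] $\mathcal M^c$ is the category of $R$-modules supported in codimension at least $c$, and $K^c=K_0(\mathcal M^c)$. The subgroup $G^c\subseteq K^c$ is generated by the classes $[R/G]$, with $G$ Gorenstein of height $c$.
\item[$(iv)$] Triangulated subcategories are full and closed under isomorphisms. They need not be closed under direct summands.
\end{itemize}

\section{Preliminaries}

\subsection{Fundamentals of linkage}
Let $A$ be a Gorenstein local ring. For a Cohen--Macaulay module $M$ of codimension $c$, put $M^\vee=\Ext^c_A(M,A)$. Let $K\subsetneq I$ have height $c$, with $K$ Gorenstein and $I$ Cohen--Macaulay. By \cite{PS,Sch}, the ideal $J=K:I$ is Cohen--Macaulay of height $c$, it is linked to $I$, and there is an exact sequence
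\begin{equation}\label{link}
0\longrightarrow (A/J)^\vee\longrightarrow A/K\longrightarrow A/I\longrightarrow 0 .
\end{equation}
Perfect ideals of height two are licci \cite[Theorem~3.2]{PS}. If $\underline f\subseteq I$ is a regular sequence and $I/(\underline f)$ is licci or glicci, then so is $I$, because links lift by taking inverse images.

We use prime avoidance in the following form \cite[Theorem~124]{Kap}. If $(x)+\fa$ lies in none of finitely many primes, then some element of $x+\fa$ lies in none of them. We also need a version for modules.

\begin{lem}\label{avoid}
Let $L\subseteq M$ be modules and let $\Sigma$ be a finite set of primes with $L_\p=M_\p$ for $\p\in\Sigma$. For each $\p\in\Sigma$ let $V_\p$ be a proper subspace of $M\otimes\kappa(\p)$. Then every coset of $L$ contains an element that lies in no $V_\p$.
\end{lem}

\begin{proof}
Order $\Sigma$ so that no prime contains an earlier one, and treat the primes in turn. If the current element lies in $V_\p$, add $r\lambda$, where $\lambda\in L$ is not in $V_\p$, and $r$ lies in all earlier primes but not in $\p$.
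\end{proof}

\subsection{Derived categories}
Let $\Dsg(A)$ be the quotient of $D^b(\md A)$ by the perfect complexes. We use the following facts.
\begin{itemize}
\item[(D1)] If $A$ is Gorenstein and $E$ is MCM, then $\Hom_A(E,N)\to\Hom_{\Dsg(A)}(E,N)$ is surjective for every module $N$ \cite{Buc}.
\item[(D2)] The functor $D^b(\mathcal M^c)\to D^b(\md R)$ is fully faithful. This is \cite[Lemma~2.1]{Orl}, applied to each closed set of codimension at least $c$.
\item[(D3)] If $X,Y$ are perfect complexes and the support of $X$ lies in that of $Y$, then $X$ is a direct summand of an object of the triangulated subcategory generated by $Y$ (Hopkins--Neeman \cite{Nee}).
\item[(D4)] Let $\mathcal T$ be a triangulated subcategory of an essentially small triangulated category $\mathcal D$, and suppose every object of $\mathcal D$ is a direct summand of an object of $\mathcal T$. Then $\mathcal T$ contains every object whose class in $K_0(\mathcal D)$ is zero (Thomason \cite[Theorem~2.1]{Tho}).
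\end{itemize}

\subsection{Chow groups and alterations}
We use intersection theory over a regular base as in \cite[Section~20.1]{Ful}, together with the following results.
\begin{itemize}
\item[(C1)] The kernel of $K^j\to K^{j-1}$ is generated by the classes $[R/(P,f)]$ with $\height P=j-1$ and $f\notin P$. This is the localization sequence \cite[Section~7.5]{Qui}.
\item[(C2)] For $j>0$, the group $\CH^j(R)$ is killed by $(j-1)!$. Indeed, if $\height P=j$, then $Z=V(P)$ is regularly embedded outside a closed set of codimension greater than $j$. There, Riemann--Roch without denominators gives $c_j(\mathcal O_Z)=(-1)^{j-1}(j-1)!\,[Z]$ \cite[Example~15.3.1]{Ful}. The left side vanishes because $R/P$ has a finite free resolution.
\item[(C3)] Every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\mathbb Z$ (Popescu \cite{Pop}).
\item[(C4)] Every integral scheme of finite type over $\mathbb Z_{(p)}$ has a projective alteration with regular source whose degree is a power of $p$ (Temkin \cite[Theorem~1.2.5]{Tem}, refining de Jong and Gabber).
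\item[(C5)] The spectrum of an excellent domain of dimension at most three has a projective resolution of singularities (Cossart--Piltant \cite{CP}; see \cite[Section~2]{BMP} for projectivity).
\end{itemize}

\section{Gorenstein links and cones}

In this section $(A,\n)$ is a Gorenstein local ring of dimension at least two. The functor $X\mapsto X^\dagger=\RHom_A(X,A)[2]$ is a duality on $\Dsg(A)$. It agrees with $(-)^\vee$ on Cohen--Macaulay modules of codimension two.

We call an object $\Gamma$ of $\Dsg(A)$ \emph{elementary} if $\Gamma\cong A/G$ for a Gorenstein ideal $G$ of height two. In that case $\Gamma^\dagger\cong\Gamma$. Complete intersections show that the zero object is elementary.

\begin{lem}\label{represent}
Let $I$ be a Cohen--Macaulay ideal of height two, and let $\varphi:\Gamma\to A/I$ be a morphism in $\Dsg(A)$ with $\Gamma$ elementary. Then there is a Gorenstein ideal $G'\subseteq I$ of height two such that $\varphi$ is isomorphic to the natural surjection $A/G'\to A/I$.
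\end{lem}

\begin{proof}
Write $\Gamma\cong A/G$. A generator of $\Ext^1_A(G,A)\cong A/G$ defines an extension
\[
0\longrightarrow A\longrightarrow E\xrightarrow{\ \pi\ } G\longrightarrow 0
\]
with $\Ext^i_A(E,A)=0$ for $i>0$. Thus $E$ is MCM, and it is free of rank two at primes of height at most one. In $\Dsg(A)$ we have $\Gamma\cong E[1]$ and $A/I\cong I[1]$. By (D1), $\varphi[-1]$ is represented by a homomorphism $\alpha:E\to I$, which we regard as an element of $E^*=\Hom_A(E,A)$. We may add to it any element of $IE^*$, since such a map $E\to I$ factors through a free module.

\smallskip\noindent\textbf{1. Choosing $\alpha$.}
By Lemma~\ref{avoid} we may assume that $\alpha$ is nonzero in $E^*\otimes\kappa(\p)$ for every minimal prime $\p$. Then $\alpha$ vanishes at only finitely many primes of height one. By the same lemma, choose $\beta\in IE^*$ that is nonzero at those primes and linearly independent of $\alpha$ at the minimal primes.

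There are finitely many primes of height one at which $\alpha$ and $\beta$ are dependent. Choose $r\in A$ that lies in those where $\alpha\ne0$ and in none of those where $\alpha=0$. Then $\alpha+r\beta$ vanishes at no prime of height at most one. Replace $\alpha$ by it. Now $G'=\alpha(E)\subseteq I$ has height two.

\smallskip\noindent\textbf{2. The ideal $G'$ is Gorenstein.}
The alternating form $(e,e')\mapsto\pi(e)e'-\pi(e')e\in\ker\pi=A$ defines a map $\theta:E\to E^*$. It is bijective in codimension at most one and both modules satisfy $(S_2)$, so it is bijective. For the same reason, the map $A\to\ker\alpha$ sending $1$ to $\theta^{-1}(\alpha)$ is bijective. We obtain an exact sequence $0\to A\to E\to G'\to0$.

By the depth lemma $A/G'$ is Cohen--Macaulay, and its canonical module $\Ext^1_A(G',A)$ is cyclic. Hence $G'$ is Gorenstein. Finally, $E\to G'$ is an isomorphism in $\Dsg(A)$, and it identifies $\alpha$ with the inclusion $G'\subseteq I$.
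\end{proof}

\begin{prop}\label{moves}
Let $I$ be a Cohen--Macaulay ideal of height two, let $X=A/I\in\Dsg(A)$, and let $\Gamma$ be elementary. Each of the following objects is isomorphic to $A/I'$ for some $I'$ in the Gorenstein linkage class of $I$:
\begin{enumerate}
\item[(a)] the cone of any morphism $\varphi:\Gamma\to X$, and in particular $X\oplus\Gamma[1]$;
\item[(b)] $X\oplus\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\sigma Y=Y^\dagger[1]$, so that $\sigma\sigma Y\cong Y$. Link $I$ to $J$ by a complete intersection $Q\subseteq\n I$. By \eqref{link}, $A/J\cong\sigma X$. Moreover $J$ is not Gorenstein, because the canonical module $I/Q$ of $A/J$ needs at least two generators. After two such links we may assume that $I$ is not Gorenstein, without changing $X$.

(a) Take $G'$ as in Lemma~\ref{represent}. Then $G'\neq I$, and \eqref{link} gives $A/(G':I)\cong\sigma(\cone\varphi)$. One more complete intersection link gives $\cone\varphi$.

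(b) Pass to $\sigma X$, apply (a) to the zero morphism, and link again. The result is
\[
\sigma(\sigma X\oplus\Gamma[1])\cong X\oplus\Gamma^\dagger\cong X\oplus\Gamma.\qedhere
\]
\end{proof}

Let $\mathcal F(A)$ be the smallest class in $\Dsg(A)$ that contains the elementary objects and is closed under extensions. Put
\[
\mathcal S(A)=\{X\mid X[i]\in\mathcal F(A)\text{ for all }i\in\mathbb Z\}.
\]
This class is closed under shifts and extensions, so it is a triangulated subcategory. It corresponds to the modules called strongly type~(i) in \cite[Section~9]{Som}.

\begin{cor}\label{filtered}
If $I$ is Cohen--Macaulay of height two and $A/I\in\mathcal F(A)$, then $I$ is glicci.
\end{cor}

\begin{proof}
Suppose $A/I$ is an iterated extension of $r\geq1$ elementary objects. By the octahedral axiom there is a triangle $\Gamma\to A/I\to X'\to$, with $\Gamma$ elementary and $X'$ an iterated extension of $r-1$ elementary objects. Applying Proposition~\ref{moves}(a) $r$ times, we reach an ideal $I'$ with $A/I'=0$ in $\Dsg(A)$. This ideal is perfect of height two, hence licci.
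\end{proof}

The next lemma is a version of \cite[Lemma~10.9]{Som}.

\begin{lem}\label{propagate}
Suppose that a Gorenstein ideal $H$ of height two links two Gorenstein ideals $G$ and $G'$. If $A/H\in\mathcal S(A)$, then $A/G$ and $A/G'$ lie in $\mathcal S(A)$.
\end{lem}

\begin{proof}
Write $\Theta,\Gamma,\Gamma'$ for $A/H,A/G,A/G'$. Rotating \eqref{link} gives triangles
\[
\Gamma[i]\to\Gamma'[i+1]\to\Theta[i+1]\to,\qquad
\Theta[i-1]\to\Gamma[i-1]\to\Gamma'[i]\to,
\]
and the same triangles with $\Gamma$ and $\Gamma'$ interchanged. Both $\Gamma$ and $\Gamma'$ lie in $\mathcal F(A)$. By induction on $|i|$, so do all their shifts.
\end{proof}

\section{Glicci ideals and the Grothendieck group}

We return to the regular local ring $R$. We first choose a complete intersection over which finitely many given complete intersections become objects of $\mathcal S$. The construction is modeled on \cite[Theorem~10.12]{Som}.

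\begin{lem}\label{ambient}
Let $c\ge3$, let $Q_1,\ldots,Q_s$ be complete intersections of height $c$, and let $\fa$ have height at least $c$. There is a regular sequence $f_1,\ldots,f_{c-2}$ in $\fa\cap Q_1\cap\cdots\cap Q_s$ such that every $R/Q_l$ lies in $\mathcal S(A)$, where $A=R/(f_1,\ldots,f_{c-2})$.
\end{lem}

\begin{proof}
For each $Q$ in the list fix generators $y_1,\ldots,y_c$. Choose successively
\[
f_j\in\fa\cap\bigcap_Q\m(y_1,\ldots,y_{j+2})\qquad(1\le j\le c-2)
\]
outside the minimal primes of $(y_1,\ldots,y_{i+2},f_{i+1},\ldots,f_{j-1})$, for all $Q$ and all $0\le i\le j-1$. This is possible: by induction those primes have height $j+1$, and the displayed ideal has height at least $j+2$.

Fix $Q$. For $0\le i\le c-2$, the ideal
\[
H_i=(y_1,\ldots,y_{i+2},f_{i+1},\ldots,f_{c-2})
\]
is a complete intersection of height $c$ that contains every $f_j$. Taking $i=0$ shows that the $f_j$ form a regular sequence and that $R/H_0$ is a perfect $A$-module. Hence $R/H_0\in\mathcal S(A)$.

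For $i\ge1$ put $Z=(y_1,\ldots,y_{i+1},f_{i+1},\ldots,f_{c-2})$. Then $f_i\equiv by_{i+2}\pmod Z$ for some $b\in\m$, and this product is regular on $R/Z$. Therefore $H_{i-1}=Z+(by_{i+2})$ links $H_i=Z+(y_{i+2})$ to $Z+(b)$. The images of these three ideals in $A$ are Gorenstein of height two. By Lemma~\ref{propagate} and induction, $R/H_i\in\mathcal S(A)$ for all $i$. Since $H_{c-2}=Q$, we are done.
\end{proof}

Define an endomorphism of $K^c$ by $[M]^\vee=\sum_i(-1)^{i-c}[\Ext^i_R(M,R)]$. It fixes every element of $G^c$.

\begin{prop}\label{criterion}
A Cohen--Macaulay ideal $I\subseteq R$ of height $c\ge3$ is glicci if and only if $[R/I]\in G^c$.
\end{prop}

\begin{proof}
If $K$ links $I$ to $J$, then $[R/I]=[R/K]-[R/J]^\vee$ by \eqref{link}. This proves that the condition is necessary.

Conversely, suppose $[R/I]=\sum_a[R/G_a]-\sum_b[R/G'_b]$, with $G_a,G'_b$ Gorenstein of height $c$. Then
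\[
Y=R/I\oplus\bigoplus_bR/G'_b\oplus\bigoplus_a(R/G_a)[1]
\]
has class zero in $K_0(D^b(\mathcal M^c))=K^c$.

Let $\mathcal T\subseteq D^b(\mathcal M^c)$ be the triangulated subcategory generated by the modules $R/Q$, with $Q$ a complete intersection of height $c$. Every object of $D^b(\mathcal M^c)$ is a perfect $R$-complex supported in some $V(Q)$. By (D2) and (D3) it is a direct summand of an object of $\mathcal T$. Hence $Y\in\mathcal T$ by (D4).

So $Y$ is built from finitely many modules $R/Q_l$ by shifts, cones and isomorphisms in $D^b(\mathcal M^c)$. This construction involves finitely many bounded complexes over $\mathcal M^c$. One ideal $\fa$ of height at least $c$ annihilates all their terms, so the construction takes place in $D^b(\md R/\fa)$.

Choose $A$ as in Lemma~\ref{ambient}. Restriction of scalars gives an exact functor $D^b(\md R/\fa)\to\Dsg(A)$ that sends each $R/Q_l$ into $\mathcal S(A)$. It therefore sends $Y$ into $\mathcal S(A)$. The modules $R/G_a$ and $R/G'_b$ are elementary over $A$. By Proposition~\ref{moves}, the Gorenstein linkage class of $IA$ contains an ideal $I'$ with $A/I'\cong Y$. This ideal is glicci by Corollary~\ref{filtered}. Hence $IA$ is glicci, and so is $I$.
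\end{proof}

\section{Comparison with Chow groups}

We need to know that the relations defining $\CH^c(R)$ lie in $G^c$. The first step is to replace modules by cyclic ones.

\begin{lem}\label{cyclic}
Let $B=R/(q_1,\ldots,q_h)$ be a complete intersection of codimension $h\ge2$, and let $N$ be an MCM $B$-module. There is a Cohen--Macaulay ideal $J$, with the same radical as $(q_1,\ldots,q_h)$, such that $R/J$ has a finite filtration with one factor $N$ and all other factors isomorphic to $B$. If $\p$ is a minimal prime of $J$ and $N_\p$ is free over $B_\p$, then $J_\p$ is licci.
\end{lem}

\begin{proof}
Put $A=R/(q_1,\ldots,q_{h-2})$ and $\mathfrak b=(q_{h-1},q_h)A$, so that $\mathfrak b^i/\mathfrak b^{i+1}\cong B^{i+1}$. For $k\gg0$ choose a surjection $\mathfrak b^k\to N$, and let $J$ be the inverse image in $R$ of its kernel. This gives the filtration, which shows that $J$ is Cohen--Macaulay. If $N_\p$ is free, then $JA_\p$ is a perfect ideal of height two in $A_\p$. Hence it is licci, and so is $J_\p$.
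\end{proof}

\begin{lem}\label{divisor}
Let $c\ge3$, let $P$ be a prime of height $c-1$, and let $f\in\m\setminus P$. Then $[R/(P,f)]\in G^c$.
\end{lem}

\begin{proof}
Steps~1 and~2 adapt \cite[Lemma~2.1]{MN} and \cite[Propositions~8.1 and~8.4]{Som}. In both, $J$ is a Cohen--Macaulay ideal of height $c-1$, the element $g\in\m$ is regular on $R/J$, and we show that $[R/(J,g)]\in G^c$.

\smallskip\noindent\textbf{1. The case where $J$ is generically Gorenstein.}
The canonical module of $R/J$ is isomorphic to a proper ideal $L/J$, and hence also to $g(L/J)$. So $L$ and $J+gL$ are Gorenstein of height $c$ \cite[Proposition~3.3.18]{BH}. Now use the exact sequence
\[
0\longrightarrow R/L\xrightarrow{\ g\ }R/(J+gL)\longrightarrow R/(J,g)\longrightarrow0.
\]

\smallskip\noindent\textbf{2. The case where $J$ is generically licci.}
Let $\p_1,\ldots,\p_s$ be the minimal primes of $J$. We induct on the total number of links needed to take the ideals $J_{\p_i}$ to complete intersections. If it is zero, Step~1 applies.

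Otherwise let $C_i\subseteq J_{\p_i}$ be the first linking ideal of a shortest chain, or $C_i=J_{\p_i}$ if $J_{\p_i}$ is a complete intersection. Choose generators $x_{i1},\ldots,x_{i,c-1}\in J$ of $C_i$. Let $\mathfrak c_i=R\cap\p_iC_i$, a $\p_i$-primary ideal, and choose $u_i\in\bigcap_{l\ne i}\mathfrak c_l\setminus\p_i$. The ideal $J\cap\bigcap_i\mathfrak c_i$ has height $c-1$. Adding suitable elements of it to the $c-1$ elements $\sum_iu_ix_{ij}$, we obtain a regular sequence. By Nakayama's lemma it generates an ideal $C\subseteq J$ with $C_{\p_i}=C_i$ for all $i$.

The link $J_1=C:J$ agrees with $C$ at primes that do not contain $J$. So it is generically licci and needs fewer links than $J$. After adding an element of $J$ to $g$, we may assume that $g$ is regular on $R/C$. Reducing \eqref{link} modulo $g$ gives
\[
[R/(J,g)]=[R/(C,g)]-[R/(J_1,g)]^\vee,
\]
which lies in $G^c$ by induction.

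\smallskip\noindent\textbf{3. The prime $P$.}
Choose $q_1,\ldots,q_{c-1}\in P$ that generate $PR_P$. A prime of height at most $c-1$ that contains $f$ does not contain $P$. So, after adding elements of $P^2$, we may assume that $f,q_1,\ldots,q_{c-1}$ is a regular sequence.

Let $B=R/(q_1,\ldots,q_{c-1})$, and let $N$ be an MCM syzygy of $R/P$ over $B$. At a minimal prime $\p$ of $B$, the module $(R/P)_\p$ is $B_\p$ or zero, so $N_\p$ is free. Hence the ideal $J$ of Lemma~\ref{cyclic} is generically licci. The element $f$ is regular on $B$, on $R/P$ and on its syzygies. Therefore
\[
[R/(P,f)]\equiv\pm[N/fN]\equiv\pm[R/(J,f)]\pmod{\mathbb Z\,[B/fB]}.
\]
Step~2 completes the proof.
\end{proof}

\begin{thm}\label{comparison}
Let $R$ be a regular local ring and let $c\ge3$.
\begin{enumerate}
\item[(a)] If $\CH^j(R)=0$ for all $j\ge c$, then every Cohen--Macaulay ideal of height $c$ is glicci.
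\item[(b)] If every Cohen--Macaulay ideal of height $c$ is glicci, then $2\CH^{c+1}(R)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) We show that $[R/P]\in G^c$ for every prime $P$ of height $j\geq c$, by descending induction on $j$. Since $\CH^j(R)=0$, the class $[R/P]$ is an integral combination of classes of primes of larger height and of classes $[R/(P',f)]$ with $\height P'=j-1$. The latter vanish in $K^c$ if $j>c$, and lie in $G^c$ by Lemma~\ref{divisor} if $j=c$. Thus $K^c=G^c$, and Proposition~\ref{criterion} applies.

(b) Every module in $\mathcal M^c$ is a module over a complete intersection of codimension $c$, over which it has an MCM syzygy. By Lemma~\ref{cyclic}, $K^c$ is therefore generated by the classes $[R/J]$ with $J$ Cohen--Macaulay of height $c$. The hypothesis gives $K^c=G^c$, so $x^\vee=x$ for all $x\in K^c$.

Let $P$ be a prime of height $c+1$. The module $\Ext^{c+1}_R(R/P,R)$ has rank one over $R/P$, and the other $\Ext$ modules lie in $\mathcal M^{c+2}$. So $[R/P]^\vee\equiv-[R/P]$ modulo the image of $K^{c+2}$. Hence there is an element $z$ in the image of $K^{c+2}\to K^{c+1}$ such that $2[R/P]-z$ maps to zero in $K^c$. Apply (C1) and take cycles of codimension $c+1$.
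\end{proof}

\section{Moving cycles by complete intersection links}

\subsection{Perturbing a chain of links}
Let $(A,\n)$ be a regular local ring and let $I$ be a licci ideal of height $N$. A \emph{step} replaces $I$ by $(\underline x):I$, where $\underline x\subseteq I$ is a regular sequence of length $N$. Let $\ell(I)$ be the least number of steps leading to the unit ideal. Thus $\ell(A)=0$, and $\ell(I)=1$ for a complete intersection.

\begin{lem}\label{perturb}
There are $x_1,\ldots,x_N\in I$ and $t\ge1$ with the following property. Whenever $x_i'-x_i\in\n^tI$ for all $i$, the sequence $\underline x'$ is regular and $\ell((\underline x'):I)<\ell(I)$.
\end{lem}

\begin{proof}
Take a shortest chain $I=I_0,I_1,\ldots,I_r=A$, with $I_k=(\underline x^{(k)}):I_{k-1}$, and put $\underline x=\underline x^{(1)}$. Let $a_1,\ldots,a_\mu$ generate $I$, and put $A'=A[s_{iv}]_{(\n,s)}$. A matrix $\tau$ with entries in $\n$ defines a retraction $\tau:A'\to A$, whose kernel is generated by the regular sequence $s-\tau$.

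Links specialize along $\tau$ in the following sense (cf.\ \cite[Lemma~2.12]{HU}). Let $J\subseteq A'$ be Cohen--Macaulay of height $N$, and let $\underline z\subseteq J$ be $N$ elements such that $\tau(\underline z)$ is a regular sequence. Then $B=A'/(\underline z)$ is a complete intersection, and $s-\tau$ is regular on $B$ and on the MCM $B$-module $A'/J$. Hence $\Hom_B(A'/J,B)$ commutes with reduction modulo $s-\tau$. This says that $\tau((\underline z):J)=(\tau(\underline z)):\tau(J)$.

Put $z^{(1)}_i=x_i+\sum_vs_{iv}a_v$ and $J_1=(\underline z^{(1)}):IA'$. At $\tau=0$ this specializes to $I_1$. Lift $\underline x^{(2)}$ to $\underline z^{(2)}\subseteq J_1$, put $J_2=(\underline z^{(2)}):J_1$, and continue. Then $J_k$ specializes to $I_k$, so $J_r=A'$.

Part of a system of parameters of $A$ remains so after a sufficiently small $\n$-adic perturbation. Hence there is a $t$ such that every $\tau(\underline z^{(k)})$ is regular whenever $\tau$ has entries in $\n^t$. For such $\tau$, the ideals $\tau(J_k)$ lead from $(\tau(\underline z^{(1)})):I$ to $A$ in $r-1$ steps. Every $\underline x'$ in the statement has the form $\tau(\underline z^{(1)})$.
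\end{proof}

\subsection{The moving lemma}
In order to use (C3), we work with a local homomorphism $R_0\to R$ of regular local rings, which need not be flat. Fix $j\ge1$ and $m\ge1$. Put $\PP_0=\mathbb P^m_{R_0}$ and $\PP=\mathbb P^m_R$, with the natural maps $\phi:\PP\to\PP_0$ and $\pi:\PP\to\Spec R$. If a closed subset of $\PP$ has codimension at least $m+i$, then its image under $\pi$ has codimension at least $i$.

Call a closed set $W\subseteq\PP_0$ \emph{small} if $\pi(\phi^{-1}W)$ has codimension at least $j$. For a perfect complex $C$ on $\PP_0$ with small support, let
\[
\cl(C)\in\CH^j(R)
\]
be the alternating sum of the codimension $j$ cycles of the homology modules of $R\pi_*L\phi^*C$. We call $C$ \emph{negligible} if $\cl(C(d))=0$ for every $d\in\mathbb Z$.

If two terms of a triangle are negligible, so is the third. The dual of a negligible complex is also negligible. Indeed, by duality for $\pi$, the direct image of $L\phi^*C^*(d)$ is a shift of the $R$-dual of the direct image of $L\phi^*C(-d-m-1)$, and dualizing over $R$ changes a codimension $j$ cycle only by a sign.

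\begin{thm}\label{moving}
Let $Y\subseteq\PP_0$ be a small closed subscheme. Suppose that at every point of $Y$ its ideal is licci of height $N$, where $N\ge m+j$. Then $\mathcal O_Y$ is negligible.
\end{thm}

\begin{proof}
We divide the proof into three steps.

\smallskip\noindent\textbf{1. Global complete intersections.}
Suppose that $W=V(F_1,\ldots,F_N)$ is small and has codimension $N$, where the $F_i$ are forms of degrees $d_i$. Then $L\phi^*\mathcal O_W$ is the tensor product of the complexes $\kappa_i=[\mathcal O(-d_i)\xrightarrow{F_i}\mathcal O]$ on $\PP$. Let $h$ be the hyperplane class, and let $V\subseteq\PP$ be an integral closed subscheme.

In the Grothendieck group of coherent sheaves on $V\cap V(F_i)$, the class of $\mathcal O_V\otimes\kappa_i$ is $[\mathcal O_{V\cap V(F_i)}]$ if $F_i$ is nonzero on $V$, and $[\mathcal O_V]-[\mathcal O_V(-d_i)]$ otherwise. In both cases, modulo sheaves of codimension at least two in $V$, it is the class of a divisor that represents $d_ih\cap[V]$.

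By induction, the class of $L\phi^*\mathcal O_W(d)$ on $\phi^{-1}W$ equals that of a cycle $z$ of codimension $N$, modulo sheaves of larger codimension, and $z$ represents $d_1\cdots d_N\,h^N\cap[\PP]$. This class is zero because $N>m$. Now $\cl(\mathcal O_W(d))$ equals $\pi_*z$ if $N=m+j$, and is zero for reasons of dimension if $N>m+j$. So $\mathcal O_W$ is negligible.

\smallskip\noindent\textbf{2. Choosing a link.}
Let $F\subseteq\PP_0$ be the closed fiber, and suppose $\eta\in Y\cap F$. Let $\mathfrak i$ be the homogeneous ideal of $Y$ and $\mathfrak q$ the homogeneous prime of $\eta$. Choose a variable $X_0\notin\mathfrak q$. Apply Lemma~\ref{perturb} to the ideal of $Y$ in $\mathcal O_{\PP_0,\eta}$, and write $x_i=G_i/H_i$ with forms $G_i\in\mathfrak i$ and $H_i\notin\mathfrak q$ of equal degree. We choose successively forms
\[
F_i=X_0^{e_i}G_i+E_i,\qquad E_i\in\mathfrak q^t\mathfrak i\qquad(1\le i\le N).
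\]
Writing $W_{i-1}=V(F_1,\ldots,F_{i-1})$, we require that $F_i$ vanish at none of the following points:
\begin{itemize}
\item[$(i)$] the generic points of $W_{i-1}$;
\item[$(ii)$] the generic points of $(W_{i-1}\cap F)\setminus Y$;
\item[$(iii)$] the images under $\phi$ of the generic points of $\phi^{-1}(W_{i-1}\setminus Y)$.
\end{itemize}

To see that this is possible, note that these finitely many points lie outside $Y$; in $(i)$ they have codimension $i-1<N$. So their homogeneous primes do not contain $\mathfrak q^t\mathfrak i$. Let $\p_1,\ldots,\p_s$ be the maximal ones among these primes. Choose forms $b_k\in\mathfrak q^t\mathfrak i\cap\bigcap_{l\ne k}\p_l$ with $b_k\notin\p_k$. For $e_i$ large, we may multiply $b_k$ by a power of a variable outside $\p_k$ so that it has the degree of $X_0^{e_i}G_i$. Let $E_i$ be the sum of those $b_k$ for which $X_0^{e_i}G_i\in\p_k$.

Put $W=W_N$. By $(i)$, it is a complete intersection of codimension $N$ containing $Y$. By $(ii)$ and $N>m$, we have $W\cap F=Y\cap F$ as sets. By $(iii)$, the set $\phi^{-1}(W\setminus Y)$ has codimension at least $N\geq m+j$, so $W$ is small.

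\smallskip\noindent\textbf{3. Induction.}
Let $Y_1$ be the residual scheme of $Y$ in $W$. At each point its ideal is the unit ideal, a complete intersection, or a link of a licci ideal. So $Y_1$ satisfies the hypotheses of the theorem. The global form of \eqref{link} is
\[
0\longrightarrow\mathcal Ext^N(\mathcal O_{Y_1},\mathcal O_{\PP_0})\bigl(-\textstyle\sum_i\deg F_i\bigr)\longrightarrow\mathcal O_W\longrightarrow\mathcal O_Y\longrightarrow0 .
\]
Since $Y_1$ is Cohen--Macaulay, the first term is a shift and twist of the dual of $\mathcal O_{Y_1}$. By Step~1, $\mathcal O_Y$ is negligible if $\mathcal O_{Y_1}$ is.

We have $Y_1\cap F\subseteq Y\cap F$ as sets. By Lemma~\ref{perturb}, the value of $\ell$ at $\eta$ is smaller for $Y_1$ than for $Y$. So finitely many links remove $\eta$ from the intersection with $F$, and they add no point to it. By Noetherian induction we reach a subscheme that is disjoint from $F$. It is empty, because $\PP_0$ is proper over the local ring $R_0$.
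\end{proof}

\subsection{Vanishing of Chow groups}

\begin{prop}\label{vanishing}
Let $R$ be a regular local ring of dimension $n$ and residue characteristic $p>0$, and let $j\ge1$.
\begin{enumerate}
\item[(a)] If $R$ is excellent and $j\ge n-3$, then $\CH^j(R)=0$.
\item[(b)] Every element of $\CH^j(R)$ is killed by a power of $p$. In particular, $\CH^j(R)=0$ if $j\le p$.
\item[(c)] Under the hypothesis of Theorem~\ref{conditional}, $\CH^j(R)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P$ be a prime of height $j$.

(a) Take $R_0=R$. By (C5), $\Spec R/P$ has a resolution $Y\subseteq\mathbb P^m_R$. Both $Y$ and $\mathbb P^m_R$ are regular, so $Y$ is a local complete intersection of codimension $m+j$. Theorem~\ref{moving} gives $[P]=\cl(\mathcal O_Y)=0$.

(b) Let $C$ be a finite free resolution of $R/P$. Choose a regular system of parameters $x_1,\ldots,x_n$, and a system of parameters $g_1,\ldots,g_n$ with $g_1,\ldots,g_j\in P$. By (C3) there is a local homomorphism $R_0\to R$, with $R_0$ regular and essentially of finite type over $\mathbb Z_{(p)}$, to which the following data descend:
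\begin{itemize}
\item the elements $x_i$ and $g_i$, with relations showing that $\sqrt{(\underline g)}=\sqrt{(\underline x)}$;
\item the complex $C$, say as $C_0$, with null-homotopies for $g_1,\ldots,g_j$.
\end{itemize}
The $x_i$ are part of a regular system of parameters of $R_0$, since their images in $\m/\m^2$ are linearly independent. Hence $(\underline g)R_0$ has height $n$, and $Z=V(g_1,\ldots,g_j)\subseteq\Spec R_0$ has codimension $j$.

Derived base change to $R$, followed by taking the cycle of codimension $j$, defines a homomorphism $\rho:G_0(Z)\to\CH^j(R)$ on the Grothendieck group of modules supported in $Z$. We have $\rho[C_0]=[P]$. So it suffices to show that $\rho[R_0/P_0]$ is killed by a power of $p$ for every $P_0\in Z$.

By (C4) and localization, $\Spec R_0/P_0$ has a regular alteration $Y\subseteq\mathbb P^m_{R_0}$ whose degree $e$ is a power of $p$. It is a small local complete intersection of codimension $m+\height P_0\ge m+j$. By base change and Theorem~\ref{moving},
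\[
\rho[R\Gamma(Y,\mathcal O_Y)]=\cl(\mathcal O_Y)=0 .
\]
The class $[R\Gamma(Y,\mathcal O_Y)]$ is $e[R_0/P_0]$ plus a combination of classes of strictly larger primes. Noetherian induction gives the first assertion. The second follows from (C2), since $(j-1)!$ is prime to $p$ for $j\le p$.

(c) The argument for (b) uses only that the local rings of $Y$ are complete intersections. Under the hypothesis, it shows that $[P]$ is also killed by an integer prime to $p$.
\end{proof}

\section{The glicci conjecture in ramified rings}

Cohen--Macaulay ideals of heights one and two in a regular local ring are licci. So in the proofs below only heights at least three need to be considered.

\begin{thm}\label{main}
Let $R$ be a regular local ring of residue characteristic $p>0$, and let $I$ be a Cohen--Macaulay ideal of positive height. Then $I$ is glicci in each of the following cases:
\begin{enumerate}
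\item[(a)] $R$ is excellent and $\dim R\le p+4$;
\item[(b)] $R$ is excellent and $\dim R/I\le 3$;
\item[(c)] $\dim R\le p+1$;
\item[(d)] $R=B[[t_1,\ldots,t_s]]$, where $B$ is a complete regular local ring with $\dim B\le p+1$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $n=\dim R$. By Theorem~\ref{comparison}(a), it suffices to show that $\CH^j(R)=0$ for $\height I\le j\le n$. In case (a), every such $j$ satisfies $j\le p$ or $j\ge n-3$. In case (b), it satisfies $j\ge n-3$. Proposition~\ref{vanishing} settles both cases.

A nonzero prime generated by part of a regular system of parameters has class zero, by the definition of the Chow group. In particular $\CH^n(R)=0$. Together with Proposition~\ref{vanishing}(b), this settles (c).

In case (d) we may assume $j>p$, so that $j\ge\dim B$. We use the classical projection argument \cite{CF,Qui}. Let $P$ have height $j$. If $P\subseteq\m_BR$, then $P=\m_BR$, and its class is zero. Otherwise, after a change of the variables $t_i$, Weierstrass preparation makes $M=R/P$ finite over $R'=B[[t_1,\ldots,t_{s-1}]]$. There is then an exact sequence
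\[
0\longrightarrow M\otimes_{R'}R\xrightarrow{\ 1\otimes t_s-t_s\otimes1\ }M\otimes_{R'}R\longrightarrow M\longrightarrow0,
\]
and $M\otimes_{R'}R$ has codimension $j-1$. Thus $[M]=0$ in $K^{j-1}$, and $[P]=0$ by (C1).
\end{proof}

\begin{thm}\label{equivalence}
Let $R$ be a regular local ring. If $\CH^j(R)=0$ for all $j>0$, then Conjecture~\ref{conj} holds for $R$. The converse is true if the residue characteristic is not two.
\end{thm}

\begin{proof}
The first assertion is Theorem~\ref{comparison}(a). In residue characteristic zero the Chow groups vanish \cite{Pan}. So assume that the residue characteristic $p$ is odd and that the conjecture holds for $R$. Then $2\CH^j(R)=0$ for all $j>0$, by Theorem~\ref{comparison}(b) if $j\ge4$ and by (C2) if $j\le3$. By Proposition~\ref{vanishing}(b), every element of $\CH^j(R)$ is also killed by a power of $p$. Hence $\CH^j(R)=0$.
\end{proof}

\begin{cor}
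Conjecture~\ref{conj} holds for every excellent regular local ring of dimension at most six.
\end{cor}

\begin{proof}
Use Theorem~\ref{main}(a) in positive residue characteristic. Otherwise use \cite{Pan} and Theorem~\ref{equivalence}.
\end{proof}

\begin{thm}\label{conditional}
Fix a prime $p$. Assume that every integral affine scheme of finite type over $\mathbb Z_{(p)}$ has a projective alteration of degree prime to $p$ whose local rings are complete intersections. Then Conjecture~\ref{conj} holds for every regular local ring of residue characteristic $p$.
\end{thm}

\begin{proof}
Combine Proposition~\ref{vanishing}(c) with Theorem~\ref{equivalence}.
\end{proof}

\section{Further Questions}

An excellent counterexample $(R,I)$ to Conjecture~\ref{conj} would have to be ramified, with $\dim R\ge p+5$ and $\dim R/I\ge4$. It would also give nonzero $p$-torsion in a Chow group of $R$. The factor two in Theorem~\ref{comparison}(b) leaves one implication open.

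\begin{question}
In residue characteristic two, does Conjecture~\ref{conj} for $R$ imply that the Chow groups of $R$ vanish?
\end{question}

Theorem~\ref{moving} requires only that $Y$ be locally licci. Hence a positive answer to the next question would prove Conjecture~\ref{conj} in full.

\begin{question}
Let $R_0$ be a regular local ring essentially of finite type over $\mathbb Z_{(p)}$, and let $P$ be a nonzero prime. Does $\Spec R_0/P$ have an alteration $Y\subseteq\mathbb P^m_{R_0}$ of degree prime to $p$ that is locally licci?
\end{question}

\end{document}
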